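\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\NN}{{\cal N}}
\newcommand{\F}{{\cal F}}
\newcommand{\qed}{\hfill\rule[-1mm]{3mm}{3mm}\medskip}
\def\0{{\bf 0}}

\begin{document}

\title{\bf Power-law roughness of the interface for ballistic deposition in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider lattice ballistic deposition (BD) on a $d$-dimensional substrate, with any finite-range sticking rule. Penrose showed that the squared surface width $w^2(t)$ grows at least logarithmically when $d=1$ and stays away from zero when $d\geq2$. We prove that in every dimension $w(t)$ grows at least like $t^{c_0/d}$, where $c_0>0$ is an absolute constant. On a box of side $L$, the width is at least of order $\min(t,L)^{c_0/d}$. Thus both the growth exponent and the roughness exponent are positive in all dimensions. The results follow from polynomial anti-concentration bounds for heights and height differences, which are uniform in the initial surface.
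\end{abstract}

\section{Introduction}

In ballistic deposition (BD), particles drop one at a time onto random sites of a $d$-dimensional substrate, and each comes to rest as soon as it touches the existing deposit. The model is a standard example of kinetic roughening; see Barab\'asi and Stanley \cite{BS}. According to the scaling theory of Family and Vicsek \cite{FV} and Kardar {\em et al.} \cite{KPZ}, the width of the interface over a box of side $L$ grows like $t^\beta$ until it saturates at order $L^\alpha$. The predicted values for $d=1$ are $\alpha=1/2$ and $\beta=1/3$.

For large $d$, even the positivity of these exponents has been disputed. Wolf and Kert\'esz \cite{WK} proposed $\beta=1/(2d+1)$ for this class of growth models, and Kim and Kosterlitz \cite{KK} proposed $\beta=1/(d+2)$. Others, such as L\"assig and Kinzelbach \cite{LK}, have argued for a finite upper critical dimension, above which the exponents would vanish.

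Rigorous results on BD are fewer. Sepp\"al\"ainen \cite{Sepp} proved a law of large numbers for the interface, and Chatterjee \cite{Ch} constructed a stationary law for its gradient. Sudijono \cite{Su} has recently shown that the variance of the height is $O(t)$. The best lower bounds in the literature, as recorded in \cite{Su}, remain those of Penrose \cite{Pen}: the variance is at least of order $\log t$ if $d=1$, and at least a positive constant if $d\geq2$. The logarithmic bound adapts an argument of Pemantle and Peres \cite{PP} for planar first passage percolation; see also \cite{NP,DHHX}. Spece \cite{Sp} reports on unrefereed drafts claiming sharp exponents for some planar first passage models. We make no use of those.

In this paper we prove power-law lower bounds for lattice BD in every dimension, in both the growth regime and the saturated regime. In the language of scaling theory, $\alpha\geq c_0/d$ and $\beta\geq c_0/d$ for an absolute constant $c_0>0$. The order $1/d$ agrees with the predictions of \cite{WK,KK}, and there is no dimension in which the exponents of BD vanish. Our constant is small, and we do not obtain the conjectured value $1/3$ for $d=1$. Nor do we treat the continuum model of \cite{Pen}.

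\section{Lattice ballistic deposition}

We use the class of models defined in \cite{Pen}. A {\em displacement function} is a map $D:\Z^d\to[-\infty,\infty)$ with $D(\0)=1$, such that $\NN:=\{x:D(x)>-\infty\}$ is finite. The substrate is a set $Q\subseteq\Z^d$, finite or infinite, whose sites carry independent unit-rate Poisson processes of arrivals. The heights $\xi_{t,Q}(x)$ start from an initial surface $\xi_0:\Z^d\to\R$. An arrival at site $x$ at time $t$ changes only the height at $x$, which becomes
\[
\xi_{t,Q}(x)=\max_y\{\xi_{t-,Q}(y)+D(x-y)\}.
\]
The usual nearest-neighbour model has $D=0$ at the $2d$ neighbours of $\0$, and $D=-\infty$ further away.

For finite $Q$, the {\em width} $W_{t,Q}\geq0$ is the sample standard deviation of the heights, so that
\begin{equation}\label{width}
W_{t,Q}^2=\frac1{2|Q|^2}\sum_{x,y\in Q}(\xi_{t,Q}(x)-\xi_{t,Q}(y))^2.
\end{equation}
For $\xi_0\equiv0$, put $w^2(t):={\rm Var}[\xi_{t,\Z^d}(\0)]$. By Proposition 2.2 of \cite{Pen}, this is the limit of $W^2_{t,Q}$ along growing boxes.

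In the next three theorems,
\[
\chi:=c_0/d,
\]
where $c_0>0$ is an absolute constant, and $C$ denotes a finite constant depending only on $d$ and $\NN$. The first result strengthens Theorem 2.2 of \cite{Pen}.

\begin{theo}\label{thw}
For every $d\geq1$ and every displacement function,
\[
\liminf_{t\to\infty}t^{-\chi}w(t)>0.
\]
\end{theo}

The second result needs no thermodynamic limit, and covers arbitrarily large times on a bounded substrate.

\begin{theo}\label{thW}
For every initial surface, every finite non-empty $Q$, and all $t,r\geq1$,
\[
P[W_{t,Q}\leq r]\leq Cr\,\min(t,|Q|^{1/d})^{-\chi}.
\]
\end{theo}

Both are consequences of the following estimates.

\begin{theo}\label{thball}
For every initial surface, every substrate $Q$, and all $x\in Q$, $t\geq1$ and $a\in\R$,
\begin{equation}\label{ball1}
P[a\leq\xi_{t,Q}(x)<a+1]\leq Ct^{-2\chi}.
\end{equation}
Moreover, for $y\in Q\setminus\{x\}$,
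\begin{equation}\label{ball2}
P[a\leq\xi_{t,Q}(x)-\xi_{t,Q}(y)<a+1]\leq C\min(t,\|x-y\|_\infty)^{-\chi}.
\end{equation}
\end{theo}

Since (\ref{ball2}) is uniform in the initial surface, it applies to any stationary law for the gradient of the interface, including that of \cite{Ch}. Under every such law, height differences at distance $L$ are at least of order $L^\chi$.

\section{Constrained Poisson processes}

The height at a site is a maximum over paths. We shall condition on the optimal path, and on all the arrivals except certain ones stacked along it. What remains is a one-dimensional Poisson process, conditioned to have enough points in various intervals. This section states the result we need for such processes.

Let $N$ be a unit-rate Poisson process on $(0,T]$. Let ${\cal S}$ be a finite family of non-empty intervals $\sigma=(a,b]\subseteq(0,T]$, called {\em struts}, each with an integer threshold $m_\sigma$. We say that $\sigma$ {\em holds} if $N(\sigma)\geq m_\sigma$. Let $A$ be the event that all struts hold, and set $\mu:=P[\,\cdot\,|A]$. For $u\in(0,T]$, let $A_u$ be the event that all struts hold, except possibly those $(a,b]$ with $a<u<b$.

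\begin{theo}\label{thpo}
There is an absolute constant $c_1>0$ with the following property. Let $M,v\geq1$, and let $T$ be sufficiently large in terms of $M$ and $v$. Suppose that
\begin{equation}\label{H1}
P[A_u]\leq T^vP[A]\quad\mbox{for all }u\in(0,T],
\end{equation}
and that
\begin{equation}\label{H2}
\mu\big[N(I)\leq M|I|\mbox{ for all intervals }I\mbox{ with }|I|\geq T^{1/3}\big]\geq1/2.
\end{equation}
Then $\max_y\mu[N(0,T]=y]\leq T^{-c_1/v}$.
\end{theo}

In the application, (\ref{H1}) holds with $v$ of order $d$, because each of the polynomially many space-time vertices has at most one best path through it.

In outline, the proof runs as follows. A discrete Pr\'ekopa--Leindler inequality assigns a non-negative {\em pressure} to each strut. If the struts at some scale carry little pressure, then many points can be transferred between intervals at that scale. If the longer struts nevertheless carry much pressure, these transfers cause large fluctuations in the conditional probability of $A$ given the past. By (\ref{H1}), this cannot happen at most scales. Hence the pressure decays geometrically with the scale, at a rate at least of order $1/v$, and the counts in long intervals must fluctuate.

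\section{Proofs for lattice BD}

In this section we assume Theorem \ref{thpo}. Constants depend only on $d$ and $\NN$. To prove (\ref{ball1}) we may take $x=\0$ and $t$ large.

A {\em chain} is a sequence of arrivals $(x_1,t_1),\ldots,(x_k,t_k)$ with $t_1<\cdots<t_k\leq t$, $x_{i+1}-x_i\in\NN$ and $x_k=\0$. Its height is
\[
\eta_0(x_1)+\sum_{i=1}^{k-1}D(x_{i+1}-x_i),\qquad \eta_0(z):=\max_y\{\xi_0(y)+D(z-y)\}.
\]
The expected number of chains with $k$ arrivals is at most $(|\NN|t)^k/k!$. Every arrival raises the height at its own site. Iterating the update rule, as in Lemma 4.1 of \cite{Pen}, therefore shows that $\xi_{t,Q}(\0)$ is the greatest height of a chain, provided some chain exists.

A chain visiting a site outside $[-t^2,t^2]^d$ has at least a constant times $t^2$ arrivals. Hence
\begin{equation}\label{local}
P[\xi_{t,Q}(\0)\neq\xi_{t,Q\cap[-t^2,t^2]^d}(\0)]=O(1/t),
\end{equation}
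and we may assume $Q\subseteq[-t^2,t^2]^d$.

Call distinct sites $y,z\in Q$ {\em neighbours} if $y-z\in\NN$ or $z-y\in\NN$. If $\0$ has no neighbour, then $\xi_{t,Q}(\0)$ is a constant plus a Poisson variable of mean $t$, outside an event of probability $e^{-t}$. In that case (\ref{ball1}) holds as long as $c_0\leq1/4$. Otherwise we discard all sites without neighbours, since no chain visits them.

Divide the arrivals at each site into {\em runs}: maximal sequences of consecutive arrivals, with no arrival at a neighbour between them. The first arrival of a run is its {\em leader}, and the others are {\em followers}. The {\em slot} of a run is the time interval from its leader to the next arrival at a neighbour, or to $t$ if that is earlier. Let $X_\rho$ be the number of followers of the run $\rho$ up to time $t$.

\begin{lemm}\label{lerun}
The slots are determined by the leaders in $Q\times(0,t]$. Given these leaders, the followers of the different runs form independent unit-rate Poisson processes on their slots.
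\end{lemm}
{\em Proof.} The first arrival at a neighbour after a leader is itself a leader, which gives the first assertion. Let $U$ be the union of the slots, each placed at the site of its run. All followers lie in $U$. Slots at equal or neighbouring sites are disjoint in time. Hence, if any finite subset of $U$ is added to the leaders, the resulting configuration has the same leaders. So the configurations with the given leaders are exactly those obtained in this way. The result follows from the form of the density of a Poisson process on the finite measure space $Q\times(0,t]$. \qed

Form a directed acyclic graph whose vertices are the runs starting by time $t$, a source and a sink. Join the source to each run, with weight $\eta_0(y)$ if the run is at $y$. Join a run at $y$ to each later run at $z$, with weight $D(z-y)$, whenever $z-y\in\NN$. Join each run at $\0$ to the sink with weight zero. The height of a source-to-sink path $\gamma$ is the sum of its edge weights plus $\sum_{\rho\in\gamma}X_\rho$. A highest chain consists of whole runs, so $\xi_{t,Q}(\0)$ is the greatest height of a path.

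Number the runs in order of their starting times. We compare paths by height, breaking ties by the sum of $2^{-i}$ over the numbers $i$ of their runs. Let $\Gamma$ be the best path. Place the slots of its runs end to end, to form an interval $(0,T]$, and let $N$ be the resulting point process of followers.

\begin{lemm}\label{leden}
There is a constant $M\geq1$ such that, with probability $1-O(1/t)$, the path $\Gamma$ exists, $T\geq t^{1/2}$, and $N(I)\leq M|I|$ for all intervals $I\subseteq(0,T]$ with $|I|\geq T^{1/3}$.
\end{lemm}
{\em Proof.} Put $l:=(\log t)^2$. With probability $1-O(1/t)$, no site of $Q$ has an arrival-free interval of length $l$ starting in $[0,t]$.

Let $\theta_\rho$ and $X'_\rho$ be the slot length and the number of followers of $\rho$, without truncation at $t$. Given the past at the start of $\rho$, the variable $\theta_\rho$ is exponential with rate between $1$ and $2|\NN|$. Given also $\theta_\rho$, the variable $X'_\rho$ is Poisson with mean $\theta_\rho$. So for a large constant $\lambda\geq1$, the conditional mean of $\exp(1+X'_\rho-\lambda\theta_\rho)$ is at most $1/(2|\NN|)$.

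Call a directed sequence of runs {\em tight} if each is the first run at its site to start after its predecessor. Such a sequence is determined by its first run and its sites. Its starting times are stopping times, and each run starts no earlier than the end of the preceding slot. Apply Markov's inequality, and sum over the first run, the length $k$, and the at most $|\NN|^{k-1}$ site sequences. Outside an event of probability at most $|Q|te^{-l}$, every tight sequence satisfies
\[
\sum(1+X'_\rho)\leq\lambda\sum\theta_\rho+l.
\]

Suppose both of these events of high probability occur. Every segment of $\Gamma$ is tight, since inserting an omitted run would increase the height. Thus, for any interval $I\subseteq(0,T]$, the runs whose slots meet $I$ contain at most $\lambda(|I|+2l)+l$ arrivals. Similarly, a highest chain has no time gap longer than $l$, including at its two ends, so it contains at least $t/l-1$ arrivals. Taking $I=(0,T]$ gives $T\geq t^{1/2}$ for large $t$. The last assertion then holds with $M=2\lambda$. \qed

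\noindent{\em Proof of Theorem \ref{thball}.} Condition on the leaders. Fix a path $\gamma=(\rho_0,\ldots,\rho_{k+1})$ from source to sink, and condition also on $X_\rho$ for $\rho\notin\gamma$.

A {\em detour} is a path from some $\rho_i$ to some $\rho_j$ which is not a segment of $\gamma$ and has no intermediate vertex on $\gamma$. Every other source-to-sink path is obtained from $\gamma$ by substituting detours for non-overlapping segments. Both criteria for comparing paths are additive. Hence $\Gamma=\gamma$ if and only if every detour loses to the corresponding segment of $\gamma$. For $j=i+1$ this requirement is decided by the conditioning. For $j\geq i+2$ it takes the form
\[
X_{\rho_{i+1}}+\cdots+X_{\rho_{j-1}}\geq m_{ij},
\]
with an integer $m_{ij}$ determined by the conditioning. When the slots are placed end to end, these inequalities define a family of struts.

Let ${\cal K}$ be the $\sigma$-field generated by the leaders, $\Gamma$, and the $X_\rho$ with $\rho\notin\Gamma$. By Lemma \ref{lerun}, the law of $N$ given ${\cal K}$ is the measure $\mu$ of Section 3 for these struts. Moreover, $\xi_{t,Q}(\0)-N(0,T]$ is ${\cal K}$-measurable.

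Next we check (\ref{H1}). Under the conditioning in the first paragraph, let $q_\gamma$ be the probability that $\Gamma=\gamma$. Let $q_{\gamma,\rho}$ be the probability that $\gamma$ is the best path through the run $\rho\in\gamma$. For $\rho=\rho_n$, the latter event is obtained by dropping the requirements with $i<n<j$. So if $q_\gamma>0$ and $u$ lies in the part of $(0,T]$ belonging to $\rho$, then $P[A]=q_\gamma$ and $P[A_u]\leq q_{\gamma,\rho}$. Each run has at most one best path through it, so
\[
E\sum_{\rho\in\Gamma}\frac{q_{\Gamma,\rho}}{q_\Gamma}
\leq E\sum_\gamma\sum_{\rho\in\gamma}q_{\gamma,\rho}
\leq E[\mbox{number of runs}]\leq(2t^2+1)^dt.
\]
Therefore, with probability $1-O(1/t)$, all the ratios $P[A_u]/P[A]$ for $\Gamma$ are at most $t^{2d+3}$.

By Markov's inequality, with probability $1-O(1/t)$ the event of Lemma \ref{leden} has conditional probability at least $1/2$ given ${\cal K}$. Then $T\geq t^{1/2}$ and (\ref{H2}) holds. So with probability $1-O(1/t)$, Theorem \ref{thpo} applies with $v=10d$. This gives
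\[
P[a\leq\xi_{t,Q}(\0)<a+1]\leq t^{-c_1/(20d)}+O(1/t),
\]
which proves (\ref{ball1}) with $c_0:=\min(c_1/40,1/4)$.

For (\ref{ball2}), put $s:=\frac12\min(t,\|x-y\|_\infty)^{1/2}$. We may assume $s\geq1$. Condition on the surface at time $t-s$. By (\ref{local}), outside an event of probability $O(1/s)$, the two heights at time $t$ equal those computed using only the later arrivals within $\ell_\infty$ distance $s^2$ of $x$ and of $y$, respectively. These two local versions are conditionally independent. Applying (\ref{ball1}) to the first, with time parameter $s$, gives (\ref{ball2}). \qed

\noindent{\em Proof of Theorem \ref{thw}.} By Chebyshev's inequality, $\xi_{t,\Z^d}(\0)$ is within $2w(t)$ of its mean with probability at least $3/4$. So (\ref{ball1}) gives $C(4w(t)+1)t^{-2\chi}\geq3/4$. \qed

\noindent{\em Proof of Theorem \ref{thW}.} If $W_{t,Q}\leq r$, then by (\ref{width}) at least half of the pairs $(x,y)\in Q^2$ have heights differing by at most $2r$. By Markov's inequality and (\ref{ball2}),
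\[
P[W_{t,Q}\leq r]\leq\frac{Cr}{|Q|^2}\sum_{x,y\in Q}\big(t^{-\chi}+(1+\|x-y\|_\infty)^{-\chi}\big).
\]
Since $\chi\leq1/4$, the sum of $(1+\|x-y\|_\infty)^{-\chi}$ over $y\in Q$ is at most $C|Q|^{1-\chi/d}$. The result follows. \qed

\section{Proofs for constrained Poisson processes}

We start with a discrete Pr\'ekopa--Leindler inequality. The case $n=2$ is due to Klartag and Lehec \cite{KL}. Our proof for general $n$ follows the entropy and monotone coupling approach of Gozlan {\em et al.} \cite{GRST}. Integer parts of vectors are taken coordinatewise, and ${\bf1}:=(1,\ldots,1)$.

\begin{lemm}\label{lePL}
Let $f_1,\ldots,f_n$ and $g_0,\ldots,g_{n-1}$ be non-negative summable functions on $\Z^k$. Suppose that for all $z_1,\ldots,z_n$,
\[
\prod_{i=1}^nf_i(z_i)\leq\prod_{j=0}^{n-1}g_j\left(\left\lfloor\frac{z_1+\cdots+z_n+j{\bf1}}n\right\rfloor\right).
\]
Then $\prod_i\sum f_i\leq\prod_j\sum g_j$.
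\end{lemm}
{\em Proof.} By summing out one coordinate at a time, it suffices to treat $k=1$. We may assume that each $f_i$ is non-zero and has finite support. Let $X_i$ be the quantile function of $f_i/\sum f_i$, viewed as a random variable on $(0,1)$, and put $Y_j:=\lfloor(X_1+\cdots+X_n+j)/n\rfloor$. Writing $H$ for Shannon entropy, we have
\[
\sum_i\Big(\log\sum f_i-H(X_i)\Big)=E\log\prod_if_i(X_i)
\leq\sum_j\Big(\log\sum g_j-H(Y_j)\Big)
\]
by the hypothesis and Jensen's inequality. So it suffices to show that $\sum H(X_i)\leq\sum H(Y_j)$.

List the jump points of all the $X_i$, repeated according to jump size, as $s_1\leq\cdots\leq s_m$. Put $s_l=0$ for $l\leq0$ and $s_l=1$ for $l>m$. The level sets of the $Y_j$ are the intervals from $s_l$ to $s_{l+n}$, for $1-n\leq l\leq m$. The level sets of the $X_i$, including empty ones for skipped values, also form $m+n$ intervals. The two families have the same list of left endpoints and the same list of right endpoints.

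If two intervals have endpoints $a<a'\leq b'<b$, replace $(a,b)$ and $(a',b')$ by $(a,b')$ and $(a',b)$. By concavity, this does not decrease the sum of $-x\log x$ over the lengths $x$. It strictly decreases the sum of squared lengths, so the procedure terminates. At the end the endpoints are matched in increasing order, as they are for the $Y_j$. \qed

Let $\G$ be the finite set consisting of $T$, the integers in $[0,T]$ and the endpoints of the struts. From now on a {\em configuration} is the vector $S=(S(u))_{u\in\G}$, where $S(u):=N(0,u]$. Its mass function under $\mu$ is proportional to a product $\pi(S)$ of Poisson weights and strut indicators. Each factor is a log-concave function, with interval support, of a single difference $S(b)-S(a)$.

Suppose $n$ configurations are averaged and rounded as in Lemma \ref{lePL}. The $n$ new values of $S(b)-S(a)$ have the same sum as the old ones, and each is the floor or the ceiling of their mean. Hence this operation does not decrease the product of the $n$ values of any one factor.

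\begin{lemm}\label{lepr}
For $r\in\Z^{\cal S}$, let $Z(r)$ be the probability that $N(\sigma)\geq m_\sigma+r_\sigma$ for all $\sigma\in{\cal S}$. There are numbers $p_\sigma\geq0$ such that
\[
Z(r)\leq Z(0)\exp\Big(-\sum_\sigma p_\sigma r_\sigma\Big)\quad\mbox{for all }r\in\Z^{\cal S}.
\]
\end{lemm}
{\em Proof.} Suppose $r^1+\cdots+r^n=0$, and for each $i$ take a configuration satisfying the thresholds $m+r^i$. Their average satisfies the integer thresholds $m$, and so do its roundings. The preceding observation and Lemma \ref{lePL} give $\prod_iZ(r^i)\leq Z(0)^n$.

Since $0<Z\leq1$, the concave envelope of $\log Z$ is finite on $\R^{\cal S}$. The convex weights representing $0$ in terms of finitely many given integer points form a polytope with rational vertices. So the last inequality shows that the envelope equals $\log Z$ at $0$. Let $-p$ be a supergradient there. Then $p\geq0$, because $Z$ is non-increasing. \qed

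For an interval $I$, define the {\em pressure} $p(I):=\sum_{\sigma\supseteq I}p_\sigma$. It is non-increasing in $I$.

The next lemma uses the four functions theorem of Ahlswede and Daykin \cite{AD}. This says that if non-negative summable functions on $\Z^k$ satisfy $f_1(z)f_2(z')\leq f_3(z\wedge z')f_4(z\vee z')$ for all $z,z'$, then $\sum f_1\sum f_2\leq\sum f_3\sum f_4$.

\begin{lemm}\label{leco}
For any family of struts, let $0\in F\subseteq\G$ and let $z,z'$ be possible values of $S|_F$ under $\mu$. Suppose $0\leq z'-z\leq R$, with $R$ an integer. Then the conditional laws given $S|_F=z$ and given $S|_F=z'$ have a coupling $(S,S')$ with $0\leq S'-S\leq R$.
\end{lemm}
{\em Proof.} Regard $\pi$ as a function on all of $\Z^\G$, invariant under adding constants. Log-concavity of its factors gives $\pi(S)\pi(S')\leq\pi(S\wedge S')\pi(S\vee S')$. By the four functions theorem, this inequality survives summation over any coordinates outside $F$. Hence the conditional law of one coordinate, given those in a set containing $F$, is stochastically increasing in their values.

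Sample the coordinates outside $F$ one at a time, using common quantiles for the three boundary conditions $z\leq z'\leq z+R$. The samples remain ordered, and the third equals the first plus $R$. \qed

A {\em block} is an interval $(a,b]\subseteq(0,T]$ with integer endpoints, and a {\em pair} $(I,I')$ consists of two disjoint blocks with $I$ on the left. For a block $I=(a,b]$, let $e_I$ be the indicator of $[b,T]$.

Given a block or a pair, let $F$ be the set of points of $\G$ not interior to its blocks, and let $f$ be the mass function of $S|_F$ under $\mu$. Put $e:=e_I$ for a block and $e:=e_I-e_{I'}$ for a pair. Thus adding $e$ to $S|_F$ adds a point to $I$, or transfers a point from $I'$ to $I$. For integers $r\geq0$, set
\[
\varphi(r):=\sum_z\sqrt{f(z)f(z+re)},\qquad\omega(r):=\sum_z\min(f(z),f(z+re)).
\]
We attach the block or pair as a subscript when necessary. By the Cauchy--Schwarz inequality,
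\begin{equation}\label{CS}
\omega\leq\varphi,\qquad\varphi^2\leq\omega(2-\omega).
\end{equation}

\begin{lemm}\label{leaf}
(i) The function $f$ is log-concave, with interval support, on each line $z+\Z e$. Also $\varphi(r)\geq\varphi(r')^{r/r'}$ for $1\leq r\leq r'$.

(ii) If $I\subseteq J$ are blocks, then $\varphi_I\leq\varphi_J$.

(iii) For a pair, $\sqrt{1-\varphi_{I,I'}}\leq\sqrt{1-\varphi_I}+\sqrt{1-\varphi_{I'}}$.
\end{lemm}
{\em Proof.} Applying Lemma \ref{lePL} with $n=2$ to the coordinates outside $F$ gives
\[
f(z)f(z')\leq f(\lfloor(z+z')/2\rfloor)\,f(\lceil(z+z')/2\rceil).
\]
This proves the first assertion. It also shows that $f_r(z):=\sqrt{f(z)f(z+re)}$ satisfies
\[
f_{r-1}(z)f_{r+1}(z')\leq f_r(\lfloor(z+z')/2\rfloor)\,f_r(\lceil(z+z')/2\rceil).
\]
So $\varphi(r-1)\varphi(r+1)\leq\varphi(r)^2$, by Lemma \ref{lePL} again. Since $\varphi(0)=1$ and $\varphi$ has interval support, (i) follows.

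Summing out further coordinates can only increase $\varphi$, by the Cauchy--Schwarz inequality. This gives (ii). Finally, $\sqrt{2(1-\varphi(r))}$ is the $\ell^2$ distance between $\sqrt f$ and its translate by $re$. So (iii) follows from the triangle inequality and the same monotonicity. \qed

Fix $\Lambda\geq1$ and put $\delta:=\exp(-2\Lambda)/4$. Until the end of the proof of Lemma \ref{leit}, positive constants $c,C$ depend only on $\Lambda$. Define the {\em softness} $s(I)$ of a block, or $s(I,I')$ of a pair, to be the largest integer $r\geq0$ with $\varphi(r)\geq\exp(-\Lambda)$. It is finite, and $s(I)$ is non-decreasing in $I$. By (\ref{CS}) and Lemma \ref{leaf},
\begin{equation}\label{om}
\omega(r)\geq2\delta\quad\mbox{for }0\leq r\leq s,
\end{equation}
and
\begin{equation}\label{tri}
\min(s(I),s(I'))\geq8\Lambda r\quad\Longrightarrow\quad\varphi_I(r)\geq7/8,\quad\varphi_{I,I'}(r)\geq1/2.
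\end{equation}

Given $K$, the {\em children} of a block $I$ of length divisible by $K$ are its $K$ equal parts $I_1,\ldots,I_K$, numbered from the left. The next lemma says that softness increases with the scale, unless struts joining different children carry appreciable pressure.

\begin{lemm}\label{lesoft}
There is an integer $K=K(\Lambda)\geq8$ such that the following hold for $0<x\leq1$.

(i) Suppose at least $K/4$ indices $k<K$ satisfy $s(I_k)\geq1/x$ and $p(I_{k+1})\leq x/K^3$. Then $s(I)\geq16/x$.

(ii) Let $(I,I')$ be a pair inside a block $B$. Suppose at least $K/4$ indices $k<K$ satisfy
\[
s(I_k,I'_k)\geq1/x,\qquad p(I_{k+1})+p(I'_{k+1})-2p(B)\leq x/K^3.
\]
Then $s(I,I')\geq16/x$.
\end{lemm}
{\em Proof.} Select $m\geq K/8$ of the given indices, all of the same parity. Call the corresponding blocks $I_k$, and in case (ii) also $I'_k$, {\em selected}. Put $R:=\lfloor1/x\rfloor\geq1/(2x)$.

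Let ${\cal U}$ consist of the struts meeting at least two selected blocks, excluding in case (ii) those which contain $B$. Each such strut contains $I_{k+1}$ or $I'_{k+1}$ for some selected $k$. Hence $\sum_{\sigma\in{\cal U}}p_\sigma\leq x/K^2$.

Let $A^*\supseteq A$ be the event obtained by lowering the thresholds in ${\cal U}$ by $KR$, and put $\mu^*:=P[\,\cdot\cap A^*]/P[A]$. By Lemma \ref{lepr},
\begin{equation}\label{relax}
\mu^*-\mu\mbox{ is a non-negative measure of mass at most }2/K.
\end{equation}

Let $\nu$ be the law of $S$ conditioned only on the struts outside ${\cal U}$. Let ${\cal H}$ be generated by the increments of $S$ outside the selected blocks and, in case (ii), the sums $N(I_k)+N(I'_k)$ for selected $k$. A strut outside ${\cal U}$ either meets at most one selected block or has an ${\cal H}$-measurable count. So under $\nu$, given ${\cal H}$, the increments belonging to different selected indices are independent. Let $g_k$ be the conditional mass function of $Y_k:=N(I_k)$.

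We now define a random move, given ${\cal H}$. Whenever $g_k(y)g_k(y+R)>0$, use Lemma \ref{leco} for $\nu$ to couple the increments belonging to $k$ given $Y_k=y$ and given $Y_k=y+R$. Under this coupling, each $N(\sigma)$ changes by at most $R$. Independently for each $k$, move from $Y_k$ to $Y_k\pm R$ with probability
\[
\tfrac14\min\big(1,g_k(Y_k\pm R)/g_k(Y_k)\big)
\]
for each sign, drawing the new increments from the coupling given the old ones. Otherwise leave these increments alone. The move is reversible for $\nu$, and takes $A$ into $A^*$. Since $\mu\leq\nu/\nu[A]$, the law obtained by starting from $\mu$ is at most $\mu^*$.

Put $\alpha_k:=\min(1,g_k(Y_k+R)/g_k(Y_k))$. We claim that $E_\mu\alpha_k\geq\delta$ for large $K$. Condition under $\nu$ on ${\cal H}$ and on the increments belonging to the other indices. Let $\Theta(y)$ and $\Theta^*(y)$ be the probabilities of $A$ and $A^*$, given also $Y_k=y$. By the coupling, both $\Theta(y)$ and $\Theta(y+R)$ are at most $\Theta^*(y)$ when $g_k(y)g_k(y+R)>0$. Applying (\ref{om}) to the $k$th block or pair, we get
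\begin{align*}
2\delta&\leq\nu[A]^{-1}E_\nu\sum_y\min\big(g_k(y)\Theta(y),\,g_k(y+R)\Theta(y+R)\big)\\
&\leq\int\alpha_k\,d\mu^*\leq E_\mu\alpha_k+2/K.
\end{align*}
This proves the claim. As $\alpha_k\leq1$, it follows that $\sum_k\alpha_k\geq\delta m/2$ with $\mu$-probability at least $\delta/2$.

The Kolmogorov--Rogozin inequality \cite{Ro} says that every atom of a sum of independent integer-valued variables $\Delta_k$ is at most an absolute constant times $(\sum_k(1-\max_iP[\Delta_k=i]))^{-1/2}$. Our move fixes $Y_k$ with probability at least $1/2$, and raises it with probability $\alpha_k/4$. So, given a starting configuration in the event just described, the change in $N(I)$ is a multiple of $R$ with all atoms at most $CK^{-1/2}$.

Now take $F,f,e,\varphi,\omega$ to be those of $I$ in case (i), or of $(I,I')$ in case (ii). The move keeps $S|_F$ on its line $z+\Z e$. Let $y^*$ be the value of $N(I)$ at a mode of $f$ on that line. Fix an integer $L\geq32$ with $(\delta/8)^{32/L}\geq\exp(-1)$. If $K$ is large, then after the move $|N(I)-y^*|\geq LR$ with probability at least $\delta/4$. By (\ref{relax}), for large $K$,
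\[
\mu[|N(I)-y^*|\geq LR]\geq\delta/8.
\]
A unimodal sequence $q$ with mode $y^*$ satisfies $\sum_y\min(q(y),q(y+r))\geq\sum_{|y-y^*|\geq r}q(y)$ for $r\geq1$. Summing over lines gives $\varphi(LR)\geq\omega(LR)\geq\delta/8$. By Lemma \ref{leaf}(i), $\varphi(32R)\geq\exp(-1)$. So the softness is at least $32R\geq16/x$. \qed

Fix this $K$, and assume (\ref{H1}). For integers $u\in(0,T]$, let $\F_u$ be generated by $S$ on $[0,u]$, and define
\[
\Psi_u:=-\log P[A\,|\,A_u,\F_u]\geq0,\qquad\Psi(B):=\max_{u\in B\cap\Z}\Psi_u.
\]
We have $E_\mu\exp(\Psi_u)\leq P[A_u]/P[A]\leq T^v$. By Jensen's inequality, every block $B$ therefore satisfies
\begin{equation}\label{budget}
0\leq E_\mu\Psi(B)\leq(v+1)\log T.
\end{equation}
We shall telescope these expected maxima over scales, as in the tightness argument of Dekking and Host \cite{DH} for branching random walks.

\begin{lemm}\label{leent}
If the block $B$ has children $B_1,\ldots,B_K$, then
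\[
s(B_2,B_4)\,p(B)\leq C\Big(1+E_\mu\Psi(B)-\frac1K\sum_{k=1}^KE_\mu\Psi(B_k)\Big).
\]
\end{lemm}
{\em Proof.} Put $r:=s(B_2,B_4)$ and $\lambda:=rp(B)$. By (\ref{om}) and Lemma \ref{leco}, there are configurations $S,S'$, each with law $\mu$, for which the following event has probability at least $2\delta$: we have $0\leq S'-S\leq r$ everywhere, $S'=S$ to the left of $B_2$, and $S'=S+r$ on $B_3$.

Let $V$ be the event that $N(\sigma)\geq m_\sigma+r$ for every strut $\sigma\supseteq B$. Lemma \ref{lepr} gives $\mu[V]\leq\exp(-\lambda)$. By Doob's maximal inequality, outside an event of probability at most $\exp(-\lambda/2)$,
\[
\max_u\mu[V|\F_u](S')\leq\exp(-\lambda/2).
\]

Suppose this bound holds and the coupling event occurs, and let $u\in B_3$ be an integer. The increments of $S'$ ending at $u$ are at least those of $S$. They exceed them by $r$ when they start to the left of $B$. So any increments after $u$ which complete $S|_{[0,u]}$ to a configuration in $A$ also complete $S'|_{[0,u]}$ to one in $A\cap V$. Given $A_u$, the increments after $u$ are independent of $\F_u$. Hence
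\[
\exp(-\Psi_u(S))\leq\exp(-\Psi_u(S'))\,\mu[V|\F_u](S').
\]
Thus $\Psi(B_3)$ is larger for $S$ than for $S'$ by at least $\lambda/2$, while $\Psi(B_1)$ is the same for both. It follows that
\[
2E_\mu|\Psi(B_3)-\Psi(B_1)|\geq(\lambda/2)(2\delta-\exp(-\lambda/2)),
\]
so $\lambda\leq C(1+E_\mu|\Psi(B_3)-\Psi(B_1)|)$. Finally, $|\Psi(B_3)-\Psi(B_1)|\leq\sum_k(\Psi(B)-\Psi(B_k))$. \qed

\begin{lemm}\label{leit}
Let $\ell,n$ be positive integers. Suppose every block of length at least $\ell$, and every pair of such blocks, has softness at least $1$. Then every block $J$ of length $\ell K^n$ satisfies
\[
s(J)\geq c\exp\left(\frac{cn^2}{v\log T}\right).
\]
\end{lemm}
{\em Proof.} Subdivide $J$ repeatedly into children, and say that the resulting blocks of length $\ell K^j$ have level $j$, for $0\leq j\leq n$. Write
\[
\kappa:=1/s,\qquad\varepsilon:=\kappa(J),\qquad b(I):=p(I)+\varepsilon/(4K^3).
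\]
Let $I$ be one of these blocks. If $f(z)>0$, then at $z+e_I$ every strut containing $I$ exceeds its threshold. So $2\delta\leq\omega_I(1)\leq\exp(-p(I))$ by Lemma \ref{lepr}. Thus $\kappa$ and $b$ are non-increasing in $I$, with $\varepsilon\leq\kappa\leq1$ and $c\varepsilon\leq b\leq C$. By (\ref{tri}) and the hypothesis, pairs of these blocks satisfy
\begin{equation}\label{kpair}
\kappa(I,I')\leq\min\big(1,\,16\Lambda\max(\kappa(I),\kappa(I'))\big).
\end{equation}

First we choose a scale. Let $J^0\subset\cdots\subset J^n=J$ be the blocks containing a uniformly random point of $J$. We write ${\bf P}$ and ${\bf E}$ for random choices of blocks. Put
\begin{align*}
\theta_j&:={\bf E}\left[\log\frac{b(J^{j-1})}{b(J^j)}+\log\frac{\kappa(J^{j-1})}{\kappa(J^j)}\right],\\
\psi_j&:={\bf E}\big[E_\mu\Psi(J^j)-E_\mu\Psi(J^{j-1})\big].
\end{align*}
These numbers are non-negative. The average $\bar\theta$ of $\theta_1,\ldots,\theta_n$ satisfies
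\begin{equation}\label{thbar}
n\bar\theta\leq2\log(C/\varepsilon).
\end{equation}
By (\ref{budget}), the average of the $\psi_j$ is at most $\Delta:=(v+1)(\log T)/n$. Note that $\Delta\geq1$, since $K^n\leq T$. By Markov's inequality we can fix $j\in(n/2,n]$ with
\begin{equation}\label{scale}
\psi_j\leq6\Delta,\qquad\sum_{i=0}^{j-1}2^{-i}\theta_{j-i}\leq12\bar\theta.
\end{equation}

Let $h$ be an integer with $1\leq h\leq n/2$, and let $B$ be a uniformly random block of level $j$. Put $G_1:=B_2$, and for $i\leq h$ let $G_{i+1}$ be a uniformly random child of $G_i$. Let $G'_i$ be the corresponding block inside $B_4$. Given $B$, the laws of $G_i$ and $G'_i$ are each at most $K$ times the uniform law on the blocks of level $j-i$ in $B$. So (\ref{scale}) gives
\begin{equation}\label{logs}
{\bf E}\log\frac{b(G_{i+1})}{b(B)}+{\bf E}\log\frac{\kappa(G_{i+1})}{\kappa(G_i)}\leq C2^i\bar\theta,\qquad1\leq i\leq h,
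\end{equation}
and likewise for the primed blocks.

Next we compare softness with pressure at depth $h$. Call $G\in\{G_h,G'_h\}$ {\em regular} if each child $G^*$ of $G$ satisfies $\kappa(G^*)\leq2\kappa(G)$ and $b(G^*)\leq2b(B)$. By (\ref{logs}), both blocks are regular with probability at least $1-C2^h\bar\theta$. A regular block satisfies
\begin{equation}\label{reg}
\varepsilon\leq\kappa(G)<2K^3b(B).
\end{equation}
Indeed, if the second inequality failed, Lemma \ref{lesoft}(i) with $x=\min(1,2\kappa(G))$ would give $\kappa(G)\leq\kappa(G)/8$. By the definition of $b$, (\ref{reg}) implies $p(B)\geq b(B)/2$.

Now we work upwards. For $1\leq i\leq h$, set
\[
x_i:=16^{i-h}\min(1,32\Lambda K^3b(B)),\qquad q_i:={\bf P}[\kappa(G_i,G'_i)>x_i].
\]
Then $x_i$ lies between two constant multiples of $16^{i-h}b(B)$. By (\ref{kpair}) and (\ref{reg}), $q_h\leq C2^h\bar\theta$. If $i<h$ and $\kappa(G_i,G'_i)>x_i$, then at least $K/2$ indices $k<K$ violate the condition of Lemma \ref{lesoft}(ii) with $x=x_{i+1}$. Therefore
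\[
q_i\leq2q_{i+1}+2{\bf P}\big[p(G_{i+1})+p(G'_{i+1})-2p(B)>x_{i+1}/K^3\big].
\]
On the last event, $\log(b(G)/b(B))\geq c16^{i-h}$ for $G=G_{i+1}$ or $G=G'_{i+1}$. So (\ref{logs}) gives $q_i\leq2q_{i+1}+C8^{-i}16^h\bar\theta$. Iterating, we obtain $q_1\leq C16^h\bar\theta$.

Hence there is $c'=c'(\Lambda)>0$ such that, if $16^h\bar\theta\leq c'$, then with probability at least $1/2$ we have both $\kappa(B_2,B_4)\leq x_1$ and $p(B)\geq b(B)/2$. On that event, $s(B_2,B_4)p(B)\geq c16^h$. Averaging Lemma \ref{leent} over $B$ and using (\ref{scale}), we conclude that for some $C'=C'(\Lambda)\geq1$,
\begin{equation}\label{impl}
16^h\bar\theta\leq c'\quad\Longrightarrow\quad16^h\leq C'\Delta.
\end{equation}

Take $h$ to be the least positive integer with $16^h>C'\Delta$. If $h\leq n/2$, then (\ref{impl}) forces $\bar\theta\geq c/\Delta$, and (\ref{thbar}) gives $s(J)=1/\varepsilon\geq c\exp(cn/\Delta)$. If $h>n/2$, then $\Delta\geq c4^n$. In that case $n/\Delta$ is bounded, and the same inequality follows from $s(J)\geq1$. Since $n/\Delta\geq n^2/(2v\log T)$, the proof is complete. \qed

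\noindent{\em Proof of Theorem \ref{thpo}.} We apply Lemma \ref{leit} twice. The first application removes the dependence of the exponent on $M$.

Given the counts in one or two blocks, their points are independent and uniform under $P$, and adding a point preserves $A$. Comparing Poisson weights, we get $f(z+e_I)\geq f(z)|I|/(y+1)$, where $y$ is the value of $N(I)$ at $z$. For a pair of blocks of length at least $T^{1/3}$, (\ref{H2}) therefore gives
\begin{align*}
\varphi_{I,I'}(1)&=\sum_z\sqrt{f(z+e_{I'})f(z+e_I)}\\
&\geq E_\mu\sqrt{\frac{|I|\,|I'|}{(N(I)+1)(N(I')+1)}}\geq\frac1{2(M+1)}.
\end{align*}
In the same way, $\varphi_I(1)\geq1/(2(M+1))$ for a single block of this length.

So Lemma \ref{leit} applies with $\Lambda=\log(2M+2)$, $\ell=\lceil T^{1/3}\rceil$ and $n=\lfloor(\log T)/(4\log K)\rfloor$. Its lower bound tends to infinity with $T$. For large $T$, every block of length at least $T^{2/3}$ contains one of length $\ell K^n$, and so has softness at least $8\Lambda$. As in (\ref{tri}), $\varphi(1)\geq1/2$ for all such blocks and all pairs of them.

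We may now apply Lemma \ref{leit} with $\Lambda=1$, $\ell=\lceil T^{2/3}\rceil$ and $n=\lfloor(\log T)/(4\log K(1))\rfloor$. This time the constants are absolute. For large $T$ we obtain a block $J$ with $s(J)\geq2T^{2c_1/v}$, where $c_1>0$ is absolute. By Lemma \ref{leaf}(i), $1-\varphi_J(1)\leq1/s(J)$.

Each line $z+\Z e_J$ contains just one point at which $N(0,T]=y$. By unimodality, the maxima of $f$ on these lines sum to $1-\omega_J(1)$. Hence, by (\ref{CS}),
\[
\mu[N(0,T]=y]\leq1-\omega_J(1)\leq\sqrt{1-\varphi_J(1)^2}\leq\sqrt{2/s(J)}\leq T^{-c_1/v},
\]
as required. \qed

\end{document}
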